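\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\intercal}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

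\title{Spherical two-distance sets without an asymptotic density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_{\alpha,\beta}(d)$ be the largest number of unit vectors in $\R^d$ whose pairwise inner products all equal $\alpha$ or $\beta$. For fixed $\beta<0\le\alpha$ this number grows linearly in $d$. Jiang, Tidor, Yao, Zhang and Zhao asked for the limit of $N_{\alpha,\beta}(d)/d$, conjectured a formula for it, and proved the formula when $-\alpha/\beta<2$.

We show that the limit need not exist. It fails to exist for infinitely many pairs $(\alpha,\beta)$ with any prescribed ratio $-\alpha/\beta\ge2$. The proof encodes approximate actions of a Kazhdan group in the minimal polynomial of $(1-\alpha)/(\alpha-\beta)$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{spherical two-distance set} is a collection of unit vectors among which only two inner products occur. If the two values may depend on the dimension, the largest such set in $\R^d$ has about $d^2/2$ elements \cite{DGS}. The picture changes when they are prescribed. For $-1\le\beta<0\le\alpha<1$, a \emph{spherical $\{\alpha,\beta\}$-code} is a set of unit vectors with pairwise inner products in $\{\alpha,\beta\}$, and $N_{\alpha,\beta}(d)$ is the largest size of such a code in $\R^d$. Bukh \cite{B16} proved that $N_{\alpha,\beta}(d)=O(d)$, and Balla, Dr\"axler, Keevash and Sudakov \cite{BDKS} improved the constant. For equiangular lines, where $\beta=-\alpha$, the exact constant was found by Jiang, Tidor, Yao, Zhang and Zhao \cite{J21}. The same authors then posed the general question.

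\begin{problem}[{\cite[Problem 1.1]{J23}}]\label{prob}
For fixed $-1\le\beta<0\le\alpha<1$, find $\lim_{d\to\infty}N_{\alpha,\beta}(d)/d$.
\end{problem}

Their proposed answer depends on the two parameters
\begin{equation}\label{eq:par}
\lambda=\frac{1-\alpha}{\alpha-\beta}\qquad\text{and}\qquad p=\left\lfloor-\frac\alpha\beta\right\rfloor+1 .
\end{equation}

\begin{definition}
A \emph{$p$-coloring} of a signed graph assigns one of $p$ colors to each vertex so that positive edges join equal colors and negative edges join different colors. Let $k_p(\lambda)$ be the infimum of $n/\mult(\lambda,A)$ over the adjacency matrices $A$ of $p$-colorable signed graphs with largest eigenvalue $\lambda$. Here $n$ is the number of vertices and $\mult$ denotes eigenvalue multiplicity.
\end{definition}

\begin{conjecture}[{\cite[Conjecture 1.11]{J23}}]\label{conj}
The limit in Problem~\ref{prob} equals $k_p(\lambda)/(k_p(\lambda)-1)$, read as $1$ if $k_p(\lambda)=\infty$.
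\end{conjecture}

The conjecture was proved in \cite{J23} for $p\le2$ and for some special $\lambda$, including $1$, $\sqrt2$ and $\sqrt3$. Jiang and Polyanskii \cite{JP} proved it for all $\lambda<\lambda^*\approx2.0198$ using finite families of forbidden subgraphs. Jiang and Wang \cite{JW} showed that restricting to $p$-colorable signed graphs gives no further characterizations of that kind when $p\ge3$.

Our main result is that for every $p\ge3$ the limit in Problem~\ref{prob} can fail to exist.

\begin{theorem}\label{thm:main}
Fix an integer $p\ge3$. Every sufficiently large integer lies within distance $2$ of an algebraic integer $\lambda$ such that, for all $\alpha,\beta$ satisfying \eqref{eq:par},
\[
\liminf_{d\to\infty}\frac{N_{\alpha,\beta}(d)}d<\limsup_{d\to\infty}\frac{N_{\alpha,\beta}(d)}d .
\]
\end{theorem}

Together with the case $p\le2$ from \cite{J23}, this decides for which ratios convergence always holds.

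\begin{corollary}
Let $\rho\ge0$. The sequence $N_{\alpha,\beta}(d)/d$ converges for all $-1\le\beta<0\le\alpha<1$ with $-\alpha/\beta=\rho$ if and only if $\rho<2$.
\end{corollary}

\begin{remark}
In particular Conjecture~\ref{conj} is false for every $p\ge3$, and no other formula for the limit can replace it. The forbidden subgraph conjecture \cite[Conjecture 5.4]{J23}, which implies it, is false as well. Our proof gives no explicit value of $\lambda$, and it says nothing about integer $\lambda$.
\end{remark}

Here is the idea. Large codes correspond, roughly, to $p$-colorable signed graphs in which $\lambda$ has high multiplicity and at most $p$ eigenvalues exceed $\lambda$. If no eigenvalue exceeds $\lambda$, then disjoint copies of one graph serve in all large dimensions. We choose $\lambda$ so that every near-extremal graph consists of large blocks. Each block has an eigenvalue above $\lambda$, and its size is close to a fixed constant times a power of two. There can be at most $p$ blocks, so some sizes are missed. Four arguments are involved.

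\begin{itemize}
\item A method of Kun and Thom \cite{KT} restricts the sizes of approximate actions of a suitable Kazhdan group.
\item Congruences between roots of unity encode such actions in a matrix that is almost a direct sum of small matrices. A height argument recovers the action from the spectrum.
\item Hilbert irreducibility over cyclotomic fields turns this matrix into a signed graph almost all of whose eigenvalues are conjugates of one number $\lambda$. By the algebraic degree bound of \cite[Section 7]{J23}, every competitor then has almost the same spectrum.
\item Hoffman's theory of graphs with bounded least eigenvalue recovers the matrix from a competitor, and colorability forces the large eigenvalues.
\end{itemize}

Section~\ref{sec:red} passes from codes to signed graphs, and Section~\ref{sec:group} contains the group theory. Sections~\ref{sec:cyc}--\ref{sec:height} set up the encoding. The construction is in Section~\ref{sec:constr}, competitors are analyzed in Section~\ref{sec:struct}, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

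\section{Reduction to signed graphs}\label{sec:red}

Fix $p\ge3$ throughout. For a symmetric matrix $A$, we write $\lambda_1(A)\ge\lambda_2(A)\ge\cdots$ for its eigenvalues, $\|A\|$ for its operator norm, and $A[U]$ for a principal submatrix. We write $|A|_1$ for the sum of the absolute values of the entries, which is an upper bound for the trace norm. \emph{Switching} means conjugating by a diagonal $\pm1$ matrix.

We often work with sequences and suppress the index. Two sequences of finite lists of reals are \emph{asymptotically equidistributed} if the averages of each compactly supported continuous function over them differ by $o(1)$. Matrices are \emph{asymptotically cospectral} if their eigenvalues are asymptotically equidistributed.

The first lemma is essentially contained in \cite{J23}.

\begin{lemma}\label{lem:code}
Suppose that $\alpha,\beta$ satisfy \eqref{eq:par}.
\begin{enumerate}[label=(\alph*)]
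\item Let $A$ be the adjacency matrix of a $3$-colored signed graph on $n$ vertices, and let $\bm u$ be $1,-1,0$ on the colors $1,2,3$. If $\lambda I-A+\frac12\bm u\bm u^\T\succeq0$, then there is a code of size $n$ in dimension $n-\mult(\lambda,A)+3$.
\item A code of size $n$ in $\R^d$ yields a $p$-colorable signed graph on $n-O_{\alpha,\beta}(1)$ vertices with maximum degree at most $p\lambda^2$, with $\lambda_{p+1}(A)\le\lambda$, and with $\mult(\lambda,A)\ge n-d-O_{\alpha,\beta}(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=\alpha/(\alpha-\beta)$. Given a colored signed graph, let $A_K$ be the adjacency matrix of the complete multipartite graph on the color classes, and let $J$ be the all-ones matrix. Then
\begin{equation}\label{eq:gram}
(\alpha-\beta)(\lambda I-A+\mu J-A_K)
\end{equation}
has diagonal entries $1$ and all other entries in $\{\alpha,\beta\}$.

For (a), note that $1-\mu\le1/3$. If $\bm v$ has sums $s_1,s_2,s_3$ on the color classes, then
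\[
\bm v^\T(\mu J-A_K)\bm v=\sum s_i^2-(1-\mu)\Big(\sum s_i\Big)^2\ge\tfrac12(s_1-s_2)^2 .
\]
So \eqref{eq:gram} is a Gram matrix, and its rank is as claimed.

For (b), the structure theorem \cite[Theorem 1.7]{J23} says that after $O_{\alpha,\beta}(1)$ vectors are removed, the Gram matrix has the form \eqref{eq:gram} for a $p$-colored signed graph of maximum degree $O_{\alpha,\beta}(1)$. Both eigenvalue bounds follow, since $\mu J-A_K$ has rank at most $p$. A vertex of degree above $p\lambda^2$ has more than $\lambda^2$ neighbors of one color. With them it induces a $2$-colored signed graph. This switches to an unsigned graph, so it has an eigenvalue above $\lambda$. By interlacing there are $O_{\alpha,\beta}(1)$ such vertices, and we delete them.
\end{proof}

The next lemma shows how a large eigenvalue cluster can carry the spectrum of a smaller matrix.

\begin{lemma}\label{lem:pert}
Let $k\to\infty$ and $A=BB^\T+S$, where $B$ has $m$ columns and $\|S\|=O(1)$. Suppose that all but $o(m)$ eigenvalues of $B^\T B$ are at least $k/4$, and that $|B^\T(S+I)B|_1=o(km)$. Then the $m$ largest eigenvalues of $A$, decreased by $k-1$, are asymptotically equidistributed with the eigenvalues of $B^\T B-kI$.
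\end{lemma}

\begin{proof}
Let $P$ be the spectral projection of $BB^\T$ for $[k/4,\infty)$. Replacing $BB^\T$ by $PBB^\T P$ is a change of rank $o(m)$. The two diagonal blocks of the resulting matrix with respect to $P$ have spectra $\Omega(k)$ apart, and the off-diagonal block is bounded. So its large eigenvalues are within $O(1/k)$ of those of $BB^\T-I+P(S+I)P$ on the range of $P$. The last term has trace norm at most $(4/k)|B^\T(S+I)B|_1=o(m)$. Now apply Lidskii's inequality.
\end{proof}

\section{Property (T) argument}\label{sec:group}

The sums of at most $p$ numbers of the form $2^l$, $l\in\Z$, including the empty sum, form a closed set of dyadic rationals. We can therefore fix a power of two $q>p!$ such that
\begin{equation}\label{eq:gap}
\text{no such sum lies in }\big[\tfrac13,\ \tfrac13(1-2/q)^{-1}\big].
\end{equation}
Put $R=\F_q[t]$ and $L=\SL_4(R)$. Let $M$ be the additive group of $4\times4$ matrices over $R$, on which $L$ acts by left multiplication.

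\begin{lemma}\label{lem:group}
There is a finitely presented group $\Gamma$ with property (T) that maps onto $M\rtimes L$, has no proper subgroup of index at most $p$, and has only finite quotients whose orders lie in $\bigcup_{l}[(1-2/q)2^l,2^l]$.
\end{lemma}

\begin{proof}
Start with a finite presentation of $L$, which exists by \cite{RS}. Add generators $v^1,\dots,v^4$, where $v^i$ stands for the matrix with $i$-th column $e_1$ and other columns zero. The stabilizer $R^3\rtimes\SL_3(R)$ of $e_1$ is finitely generated, so finitely many relations make it centralize each $v^i$. A conjugate $v^i_x$ is then defined for every unimodular $x\in R^4$. Impose also
\[
(v^i)^2=1,\qquad [v^i_{e_1},v^{j}_{e_2}]=1,\qquad v^i_{e_1}v^i_{e_2}=v^i_{e_1+e_2}\qquad(1\le i,j\le4).
\]
Any two unimodular vectors $x,y$ can be moved by $L$ into $Re_1+Re_2$. Then any two of $x$, $e_3$, $y+e_3$ extend to a basis, so $v^i_x$ commutes with $v^j_{e_3}v^j_{y+e_3}=v^j_y$. Hence the $v^i_x$ generate a normal abelian subgroup of exponent two, with quotient $L$.

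The group $M\rtimes L$ is a lattice in the corresponding group over $\F_q((1/t))$, so it has property (T) \cite[Sections 1.4 and 1.7]{BHV}. By Shalom \cite[Theorem 6.7]{Sh}, finitely many of the relations of a Kazhdan group already define a Kazhdan group. We add such relations and obtain $\Gamma$.

By the congruence subgroup property \cite{BMS}, a finite quotient of $L$ is a quotient of $\SL_4(R/\mathfrak a)$ for a nonzero ideal $\mathfrak a$. So the composition factors of a finite quotient of $\Gamma$ are groups of order two and simple groups $\SL_4(R/P)$ for distinct primes $P$. We have $|\SL_4(\F_Q)|=Q^{15}\prod_{i=2}^4(1-Q^{-i})$ and $\prod_P(1-|R/P|^{-i})=1-q^{1-i}$. The claim on orders follows.

Finally, a homomorphism from $\Gamma$ to the symmetric group $S_p$ kills the simple group $\SL_4(\F_q)$. It therefore kills its normal closure $L$, and then each $v^i$ by the last displayed relation.
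\end{proof}

Let $\wt\Gamma=(\Gamma_1\times\Gamma_2)\rtimes\Z/2$, where $\Gamma_1,\Gamma_2$ are copies of $\Gamma$ exchanged by the involution. An \emph{approximate action} of $\wt\Gamma$ is a sequence of finite sets $X_n$ with a permutation for each generator, such that each relation holds at all but $o(|X_n|)$ points. Subsets $U_n\subseteq X_n$ are \emph{almost invariant} under a subgroup if $|sU_n\setminus U_n|=o(|X_n|)$ for each $s$ in that subgroup.

\begin{proposition}\label{prop:size}
Suppose that $\wt\Gamma$ acts approximately on sets of size $|X_n|\sim2^{l_n}/3$, with $l_n\in\Z$. Then along a subsequence there are $p+1$ disjoint subsets of size $\Omega(|X_n|)$ that are almost invariant under $\Gamma_1$.
\end{proposition}

The first two steps of the proof are the argument of Kun and Thom \cite{KT}; see also \cite{AT}. We include them because our actions need not be approximately free. Distances between permutations are normalized Hamming distances. We use a theorem of Becker and Chapman \cite[Theorem 1.2]{BC}: if a map from a finite group to $\operatorname{Sym}(n)$ respects every product up to distance $\eta$, then it is uniformly within $O(\eta)$ of an action on $(1+O(\eta))n$ points, with absolute implied constants.

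\begin{proof}
Suppose not, and take all limits along a nonprincipal ultrafilter. The group $\wt\Gamma$ acts on sequences of subsets modulo those of density zero. The $\Gamma_1$-invariant sets form an algebra with at most $p$ atoms, and by symmetry so do the $\Gamma_2$-invariant sets. Each factor permutes the atoms of the other, so it fixes them by Lemma~\ref{lem:group}. The two algebras therefore coincide. By \eqref{eq:gap}, it suffices to show that the size of each atom is asymptotic to the order of a finite quotient of $\Gamma$. Restricting to an atom, we may assume that both factors are ergodic, meaning that their almost invariant sets have density $0$ or $1$.

\step{Step 1: improving a permutation.}
The \emph{defect} of a permutation $\phi$ is the largest distance between $s\phi$ and $\phi s$ over the generators $s$ of $\Gamma_1$. We claim that for some $\delta>0$, every sequence $\phi_n$ of defect at most $\delta$ is within $1/10$ of a sequence of defect $o(1)$.

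The group $\Gamma_1$ acts unitarily by conjugation on the completion of the bounded sequences of matrices in the norm $\|P\|_2^2=\lim\tr(P_n^\T P_n)/|X_n|$. By property (T), the closed convex hull of the orbit of $\phi$ contains an invariant vector $P$ with $\|P-\phi\|_2^2=O(\delta)$. A diagonal argument represents $P$ by doubly stochastic matrices $P_n$.

For $\theta\in(1/2,2/3)$, the entries of $P_n$ above $\theta$ form a partial bijection, which agrees with $\phi_n$ outside a fraction $O(\delta)$ of the points. For uniformly random $\theta$, the expected number of entries where it differs from its conjugate by $s$ is $o(|X_n|)$. This follows from Cauchy--Schwarz, as only $2|X_n|$ entries are relevant. Fix $\theta_n$ that works for all generators. The domain of the partial bijection is almost invariant, so it has density $1$. This proves the claim.

\step{Step 2: a finite group.}
Applying the claim to a worst sequence, we find $\delta_n\to0$ such that every permutation of defect at most $\delta$ is within $1/5$ of one of defect at most $\delta_n$. Enlarge $\delta_n$ so that it also bounds the defects of the generators of $\Gamma_2$. Two permutations of defect $o(1)$ agree on an almost invariant set. Hence there are $\eta_n\to0$ such that any two permutations of defect at most $2\delta_n$ are at distance at most $\eta_n$ or at least $1-\eta_n$.

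So being within $\eta_n$ is an equivalence relation on the permutations of defect at most $\delta_n$, and the classes form a finite group under composition. The classes of the generators of $\Gamma_2$ satisfy its finitely many relations. They generate a finite quotient $H_n$ of $\Gamma$.

\step{Step 3: its order.}
By the theorem of Becker and Chapman, after adding $o(|X_n|)$ points we get a true action of $H_n$ by permutations whose defects are uniformly $o(1)$. As $\Gamma_2$ is ergodic, one orbit $O_n$ has density $1$.

Let $s$ be a generator of $\Gamma_1$. By averaging, there is $x\in O_n$ with $sx\in O_n$ and $s(\gamma x)=\gamma(sx)$ for almost all $\gamma\in H_n$. If $\gamma_0$ fixes $x$, then this equation holds for both $\gamma$ and $\gamma\gamma_0$ for some $\gamma$, so $\gamma_0$ fixes $sx$. Thus $\gamma x\mapsto\gamma sx$ is an automorphism of the $H_n$-set $O_n$, and it agrees with $s$ almost everywhere.

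The orbits of the automorphism group have equal sizes, so by ergodicity of $\Gamma_1$ there is only one. The point stabilizers in $H_n$ are then normal, and $|O_n|$ is the order of a quotient of $H_n$.
\end{proof}

\section{Cyclotomic argument}\label{sec:cyc}

For large $k$ and $j\ge k$, consider the finite group
\[
X=(M/t^kM)\rtimes\SL_4(R/t^j).
\]
The group $\wt\Gamma$ acts on $X$ by left multiplication, right multiplication and inversion. We identify $\Gamma$ with the left factor, and group elements with their permutation matrices. In this section and the next, a quantity attached to $X$ is \emph{bounded} if it is bounded independently of $k$ and $j$.

\step{An expander with small clusters.}
There are finite sets $\cO_1,\cO_2$ of equal size at least three, and elements $s_{ii'}\in\Gamma$ for $i\in\cO_1$, $i'\in\cO_2$, such that
\begin{equation}\label{eq:exp}
\big\|(\pi(s_{ii'}))_{i',i}\big\|\le|\cO_1|/10
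\end{equation}
for every unitary representation $\pi$ of $\Gamma$ without invariant vectors. To see this, index by a generating set $\Sigma$ with $|\Sigma|\ge3$, and put the generators on the diagonal and the identity elsewhere. If this operator had norm close to $|\Sigma|$, then $\pi$ would have an almost invariant vector. So its norm is at most $(1-c)|\Sigma|$ for some fixed $c>0$. Now index by $\Sigma^l$ for large $l$, and compose the $l$ operators that act in this way on one coordinate each.

We call the elements of $\cO=\cO_1\sqcup\cO_2$ \emph{objects}. Let $\nu\ge1$ bound the degrees of the entries of the images of all $s_{ii'}^{\pm1}$ in $L$. Let $V\le M$ consist of the matrices with entries of degree less than $\nu$, and lift each $v\in V$ to $\Gamma$. Put
\[
E_{ii'}=\sum_{v\in V}vs_{ii'} .
\]
This is the biadjacency matrix of a disjoint union of complete bipartite graphs $K_{|V|,|V|}$.

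The \emph{Fourier basis} of $\R^X$ consists of the characters of $M/t^kM$, placed on each coset of this subgroup. A \emph{state} is a pair $(\bm f,i)$ of a Fourier basis vector and an object. Either $E_{ii'}\bm f=0$, or $E_{ii'}\bm f=\pm|V|\bm f'$ for a basis vector $\bm f'$. In the second case join $(\bm f,i)$ to $(\bm f',i')$. The connected components are called \emph{clusters}. This device is modeled on the relation between lamplighter groups and percolation \cite{GZ,LNW}.

\begin{lemma}\label{lem:cluster}
All but a fraction $4q^{-k}$ of the states lie in clusters of size $O_k(1)$. For every $\eps>0$ and all large $k$, all but a fraction $\eps$ lie in clusters of size $O_\eps(1)$.
\end{lemma}

\begin{proof}
Put $|t|=q$, and let the norm of a matrix be the largest absolute value of an entry. The characters of $M/t^kM$ correspond to the matrices $\xi=\xi_1t^{-1}+\dots+\xi_kt^{-k}$, where the $\xi_l$ are constant matrices, through the pairing $\operatorname{res}\tr(\xi x)$. An element $\gamma\in L$ acts by $\xi\mapsto\xi\gamma^{-1}$ modulo $M$. The character is trivial on $V$ exactly when $\|\xi\|<q^{-\nu}$.

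For two joined states we have $\xi\equiv\xi'\gamma$ modulo $M$, where $\gamma$ is the image of $s_{ii'}$ and $\|\xi'\|<q^{-\nu}$. Both sides have norm less than $1$, so they are equal. Hence every state in the cluster of a state with character $\xi$ is determined by an object and some $\gamma\in L$ with $\|\xi\gamma^{-1}\|<1$. If $\det\xi\ne0$, this forces $\|\gamma^{-1}\|\le|\det\xi|^{-1}$, which bounds the size of the cluster.

By the Schwartz--Zippel lemma, $\det\xi=0$ with probability at most $4q^{-k}$. As $k\to\infty$, the law of $\xi$ tends to Haar measure on a ball, for which $\det\xi\neq0$ almost surely.
\end{proof}

\step{Arrows and tests.}
Fix a finite set $\mathcal S\subseteq\wt\Gamma$ that contains $1$ and all $vs_{ii'}$, such that the relations $s's=s''$ holding in $\mathcal S$ present $\wt\Gamma$. An \emph{arrow} is a matrix on $X$ together with a source object and a target object. We use the following arrows.
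\begin{itemize}
\item For $s\in\mathcal S$ and $i\ne i'$, the \emph{permutation arrow} $(s,i,i')$ from $i$ to $i'$.
\item For $i\in\cO_1$ and $i'\in\cO_2$, the arrow $E_{ii'}$ from $i$ to $i'$.
\item For the same $i,i'$ and each $v\in V$, an arrow $\Pi^v_{ii'}$ from $i'$ to $i'$. It is the diagonal projection onto $vX_0$, where $X_0$ meets each coset $Vx$ exactly once.
\end{itemize}
A \emph{test} is a set of arrows of one of two kinds:
\[
\{(s,i,i'),\,(s',i',i''),\,(s's,i,i'')\}\qquad\text{or}\qquad
\{E_{ii'}\}\cup\{\Pi^v_{ii'},\,(vs_{ii'},i,i'):v\in V\}.
\]

We shall run different tests on different eigenspaces of a cyclic shift. Give each permutation arrow $\sigma$ and each test $\kappa$ its own odd prime $\ell_\sigma$ or $\ell_\kappa$. Let $h$ be the product of these primes, and call the divisors of $h$ \emph{modes}. We declare arrows \emph{active} as follows.
\begin{itemize}
\item Every arrow of a test $\kappa$ is active in mode $\ell_\kappa$.
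\item A permutation arrow $\sigma$ is also active in mode $\ell_\sigma$, and in mode $\ell_\sigma\ell_\kappa$ for each $\kappa\ni\sigma$.
\item Each $E_{ii'}$ is also active in mode $1$.
\end{itemize}
For any arrow $\sigma$, let $z_\sigma$ be the product of the cyclotomic polynomials $\Phi_e$ over the modes $e$ in which $\sigma$ is not active.

Let $\Lambda$ be a large integer, to be fixed in Section~\ref{sec:proof}. For each object $i$, take a set $U_i=X\times\Z/h$ and copies $T_{i,1},\dots,T_{i,\Lambda}$ of $X$. Let $T$ be the disjoint union of all $T_{i,l}$. The \emph{basic matrices} are:
\begin{itemize}
\item the cyclic shift $g$ of the second coordinate, on each $U_i$;
\item $Z_\sigma=\sigma\otimes z_\sigma(g)$ from $U_i$ to $U_{i'}$, for each arrow $\sigma$ from $i$ to $i'$;
\item $F_{i,l}=I\otimes\bm 1^\T$ from $U_i$ to $T_{i,l}\subseteq T$;
\item the adjacency matrix $W$ of the bipartite graph on $T$ with block $E_{ii'}$ from $T_{i,l}$ to $T_{i',l'}$, for all $i\in\cO_1$, $i'\in\cO_2$ and $l,l'$.
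\end{itemize}
The last graph is regular of degree $D=\Lambda|V||\cO_1|$, and \eqref{eq:exp} gives
\begin{equation}\label{eq:W}
\lambda_2(W)\le D/10 .
\end{equation}

\begin{definition}
A sequence of symmetric integer matrices $W'$ \emph{models} an approximate action of $\wt\Gamma$ on sets $X'$ if, up to $o(|X'|)$ points, its index set can be identified with $X'\times\cO\times\{1,\dots,\Lambda\}$ so that the following holds. All but $o(|X'|)$ rows have exactly $D$ nonzero entries, and each of these entries joins some $(x,i,l)$ to some $(vs_{ii'}x,i',l')$.
\end{definition}

\begin{lemma}\label{lem:decode}
There is a bounded $l_0$ with the following property. Let $g',Z'_\sigma,F'_{i,l}$ and $W'=W'^\T$ be sequences of integer matrices of bounded norm between sets $U'_i,T'$, and let $n'\to\infty$. Suppose that
\[
\frac{\tr\omega'}{n'}-\frac{\tr\omega}{|X|}\to0
\]
for every product $\omega$ of at most $l_0$ basic matrices and their transposes that starts and ends at the same set, where $\omega'$ is the corresponding primed product. Then $W'$ models an approximate action on $(1+o(1))n'$ points.
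\end{lemma}

\begin{proof}
Let $P=0$ be a fixed polynomial identity with integer coefficients among the basic matrices and their transposes. If $l_0$ is large, then $\tr P'^\T P'=o(n')$, so $P'$ has $o(n')$ nonzero entries. We use only finitely many identities. Every matrix has boundedly many nonzero entries in each row and column, and every deduction below takes place in a bounded neighborhood of a point. So we argue as if the identities were exact, and the conclusions hold outside $o(n')$ points.

Since $g'^\T g'=g'^h=I$ and $h$ is odd, $g'$ becomes a permutation matrix after switching. The traces of its powers show that its cycles have length $h$. Thus $U_i'=X_i'\times\Z/h$ with $|X'_i|\sim n'$.

The matrix $Z'_\sigma$ commutes with $g'$, so it is a matrix over $\Z[x]/(x^h-1)$. It is annihilated by $(x^h-1)/z_\sigma$, so it equals $z_\sigma\sigma'$ for a matrix $\sigma'$ over $\Z[x]$. If $\sigma$ is active in mode $e$, let $\sigma'[e]$ be the value of $\sigma'$ at a primitive $e$-th root of unity $\zeta_e$. A fixed identity among the arrows active in mode $e$ also holds for the matrices $\sigma'[e]$, with adjoints in place of transposes. Indeed, after clearing denominators and multiplying by $(x^h-1)/\Phi_e$, it becomes an identity among basic matrices.

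In particular $\sigma'[e]$ is unitary if $\sigma$ is a permutation arrow. The squared modulus of an entry is then an algebraic integer with all conjugates in $[0,1]$, so it is $0$ or $1$. Hence the nonzero entries are units, and they form the graph of a bijection. For a prime $\ell$ with $e\ell\mid h$, some homomorphism $\Z[x]\to\overline{\F}_\ell$ factors through both $\Z[\zeta_e]$ and $\Z[\zeta_{e\ell}]$. So the bijection is the same in the modes $\ell_\sigma$, $\ell_\sigma\ell_\kappa$ and $\ell_\kappa$, and it depends only on $\sigma$.

The tests of the first kind show that these bijections compose as the arrows do. The arrows $(1,i,i')$ therefore identify all $X'_i$ consistently with one set $X'$. The bijection of $(s,i,i')$ then depends only on $s$, and we obtain an approximate action.

Next consider the mode $\ell$ of the test containing $E_{ii'}$. The matrices $(\Pi_{ii'}^v)'[\ell]$ are Hermitian idempotents over $\Z[\zeta_\ell]$ with sum $I$. Their diagonal entries have all conjugates in $[0,1]$, so they are diagonal $0/1$ matrices. Write $\sigma_v=(vs_{ii'},i,i')$. The identities
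\[
\Pi_{ii'}^{v}\,\sigma_{v_1}\sigma_{v_2}^\T\,\Pi_{ii'}^{v}=0\qquad(v_1\ne v_2)
\]
show that the matrices $\sigma'_v[\ell]$ have disjoint supports. Their sum is $E'_{ii'}[\ell]$. Reducing modulo $1-\zeta_\ell$, we see that the integer matrix $E'_{ii'}[1]$ is nonzero on all these supports.

Finally we have $F_{i,l}g=F_{i,l}$, $F_{i,l}^\T F_{i,l}=\sum_{c<h}g^c$ and $\sum F_{i,l}F_{i,l}^\T=hI$. These identities identify $T'$, up to switching, with $X'\times\cO\times\{1,\dots,\Lambda\}$. For $\sigma=E_{ii'}$, the identity $z_\sigma(1)F_{i',l'}^\T WF_{i,l}=Z_\sigma\sum_{c<h}g^c$ shows that the corresponding blocks of $W'$ equal $E'_{ii'}[1]$. This gives $D$ nonzero entries of the required form in each row. There are almost no others, since $\tr W'^2=(D+o(1))|T'|$.
\end{proof}

\section{The pattern graph}\label{sec:pattern}

We now combine the basic matrices into one signed graph, while keeping track of small invariant subspaces.

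\begin{definition}
Consider a bounded number of finite sets, called \emph{classes}, and of matrices between them. A subspace of the functions on their union is \emph{invariant} if it is preserved by the matrices, their transposes and the projections onto the classes. A \emph{frame} is a $\{0,\pm1\}$ matrix $\Theta$ from $X$ to a class whose columns have disjoint supports, together with an object $i(\Theta)$.

The system is \emph{split with width $w$} if the whole space is an orthogonal sum of invariant subspaces, called \emph{pieces}, of two kinds.
\begin{enumerate}[label=(\roman*)]
\item A \emph{small piece} has bounded dimension. It is spanned by $\{0,\pm1\}$ vectors, each supported on at most $w$ points of one class.
\item For each cluster there is one piece. It is spanned by the vectors $\Theta\bm f$ with $(\bm f,i(\Theta))$ in the cluster, where $\Theta$ runs over a bounded family of frames with at most $w$ nonzero entries in each column.
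\end{enumerate}
\end{definition}

The basic matrices, with classes $U_i$ and $T_{i,l}$, are split with width $h$. To see this, decompose $\R^{\Z/h}=\bigotimes_{\ell\mid h}\R^{\Z/\ell}$ into the spaces $\ker\Phi_e(g)$. Each is a tensor product of spaces of constant vectors and spaces of sum-zero vectors, so it is spanned by $\{0,\pm1\}$ vectors. In a mode $e\ne1$, the active arrows connect $X\times\cO$ only into components of size at most $2|V|$. This gives the small pieces. Mode $1$ together with $\R^T$ is spanned by the frames $I\otimes\bm1$ and $I$, and there only the $E_{ii'}$ act.

Two operations preserve splitting. The first adds a \emph{copy} of a class, joined to it by a diagonal $\pm1$ matrix. It keeps the width.

The second adds an \emph{edge class}. Take a biregular signed bipartite multigraph between two classes, possibly equal, with bounded components. Suppose that its signed biadjacency matrix $Z$ and $Z^\T$ preserve the pieces. Add its edge set as a class, with signed incidence matrices $N_1,N_2$ such that $N_2^\T N_1=Z$. The matrices $N_1^\T N_1$ and $N_2^\T N_2$ are scalar. So the spaces $\mathcal P+N_1\mathcal P+N_2\mathcal P$, for the old pieces $\mathcal P$, are invariant and mutually orthogonal. The new frames are $N_1\Theta$ and $N_2\Theta$.

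What remains is $\ker N_1^\T\cap\ker N_2^\T$, which is a sum over the components of the multigraph. Call the multigraph \emph{admissible} if this kernel is spanned by $\{0,\pm1\}$ vectors. In that case the new system is split, and its width depends only on $w$ and the sizes of the components.

Star forests are admissible because the kernel is zero. So is $E_{ii'}$, whose kernel is spanned by $4$-cycles. Each $Z_\sigma$ also comes from an admissible multigraph, since we may add pairs of parallel edges of opposite signs. First use such pairs to make it biregular. This is needed only for the projections, where all degrees are even because $z_\sigma(1)=0$. Then add $c$ pairs beside every edge. Fix an integer basis of the kernel on each component for $c=1$. For large $c$, each basis vector can be spread over parallel edges of equal sign to become a $\{0,\pm1\}$ vector. These vectors and the differences of parallel edges of equal sign span the kernel.

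\begin{definition}
The \emph{pattern graph} is built in two stages.
\begin{enumerate}
\item Start with the sets $U_i$ and $T$ and the graph $W$. Represent every other basic matrix by an admissible multigraph, and replace each of its edges by a path of three edges of the same sign. This adds two classes for each matrix. Regard $T$ as one \emph{type} and every other class as a type of its own. Two types are adjacent if an edge joins them, so only $T$ has a loop.
\item For each closed walk $\tau_1,\dots,\tau_l$ of types with $3\le l\le3l_0$, add new types $\wt\tau_1,\dots,\wt\tau_l$. The type $\wt\tau_c$ is a copy of $\tau_c$, joined to it by a positive perfect matching. The edges between $\wt\tau_c$ and $\wt\tau_{c+1}$ copy those between $\tau_c$ and $\tau_{c+1}$, with indices modulo $l$.
\end{enumerate}
Let $C$ be its adjacency matrix and $m$ its order. Number the types $1,\dots,r$ so that $T$ is type $r$. For $y\in\R^r$, let $\diag(y)$ have entry $y_\tau$ at the vertices of type $\tau$, and put $C(y)=C+\diag(y)$.
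\end{definition}

The pattern graph has bounded degree, and the size of each type is a fixed multiple of $|X|$. It has a $3$-coloring in which $T$ and the $U_i$ have color $1$: color the negative paths $1,2,3,1$, and let copies inherit colors. Between two classes it is empty, a biregular star forest, or a copy of some $E_{ii'}$. It is split, and it stays split if we add the edge classes of all these blocks. We fix a width $w$ for this last system. \emph{The width $w$ does not depend on $\Lambda$}, because $\Lambda$ changes only the number of classes.

\begin{proposition}\label{prop:pattern}
Let $C'$ be a sequence of symmetric integer matrices of order $m'\to\infty$, with indices divided into $r$ types and $|C'|_1=O(m')$. Suppose that for every $y\in\R^r$ the eigenvalue distributions of $C'(y)$ and $C(y)$ differ by $o(1)$ in total variation. Then, after $o(m')$ indices are deleted, the principal submatrix of $C'$ on type $r$ models an approximate action on $(1+o(1))|X|m'/m$ points, and $\|C'\|=O(1)$.
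\end{proposition}

\begin{proof}
For some $\eps\to0$, at most $\eps m'$ eigenvalues of $C'$ exceed $\|C\|$ in absolute value. Delete the $o(m')$ indices whose rows have $\ell^1$ norm above $\eps^{-1/10}$. If a remaining row has Euclidean norm above $\|C\|$, then the principal submatrix on its closed neighborhood has norm above $\|C\|$. By interlacing there are $O(\eps^{7/10}m')$ such rows. Delete them too. Now $\|C'\|=O(1)$, and $C'(y)$ is still asymptotically cospectral with $C(y)$.

Taking traces shows that the types have asymptotically the same proportions in $C'$ as in $C$. Comparing log-determinants for large $y$, we get
\[
\frac1{m'}\tr\log(I+\diag(x)C')-\frac1m\tr\log(I+\diag(x)C)\to0
\]
for all small positive $x\in\R^r$. These functions are analytic and uniformly bounded near $0$, so their Taylor coefficients tend to zero. Thus for every multiset of types, the sum of the normalized traces of the products of blocks along the closed walks with that multiset is asymptotically the same for $C'$ and $C$.

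Below, $\approx$ means that the difference has squared Frobenius norm $o(m')$. Walks of length two determine the Frobenius norms of all blocks. In particular, the blocks that vanish in $C$ are $\approx0$ in $C'$. Fix a walk from the second stage, and let $N_c$ be the block of $C'$ with rows $\tau_c$ and columns $\wt\tau_c$. The multiset $\{\tau_c,\tau_c,\wt\tau_c,\wt\tau_c\}$ determines $\tr(N_c^\T N_c)^2$. Hence $N_c^\T N_c\approx I$ and $N_cN_c^\T\approx I$.

Up to rotation and reversal, the multiset $\{\tau_c,\tau_{c+1},\wt\tau_{c+1},\wt\tau_c\}$ admits only the walk around this square. The one exception is $\tau_c=\tau_{c+1}=T$, where there is a second walk whose trace we have just determined. So the trace around the square is determined, and this gives
\[
C'_{\wt\tau_c\wt\tau_{c+1}}\approx N_c^\T C'_{\tau_c\tau_{c+1}}N_{c+1}.
\]
The types $\wt\tau_1,\dots,\wt\tau_l$ form an induced cycle, so the trace around it is determined as well. It follows that the normalized trace along $\tau_1,\dots,\tau_l$ is asymptotically the same in $C'$ and $C$.

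Each basic matrix is a product of at most three blocks of $C$. Apply Lemma~\ref{lem:decode} to the corresponding products of blocks of $C'$.
\end{proof}

\section{Height argument}\label{sec:height}

One well-chosen value of $y$ carries almost all the information needed in Proposition~\ref{prop:pattern}. A statement holds for \emph{rapidly growing} $a\in\mathbb N^r$ if it holds whenever $a_1$ is sufficiently large, $a_2$ is sufficiently large in terms of $a_1$, and so on.

\begin{proposition}\label{prop:height}
For every $c_1$ there is $c_2$ such that the following holds for every $\eps>0$ and all rapidly growing $a$. Let $k\to\infty$, and let $Y$ be symmetric integer matrices of order $m'$ that are asymptotically cospectral with $C(a)$ and satisfy $\sum_{x\ne x'}|Y_{xx'}|\le c_1m'$. Then we can delete $o(m')$ indices and assign types to the rest so that $C'=Y-\diag(a)$ eventually has two properties: $|C'|_1\le c_2m'$, and for all $y\in\R^r$ the eigenvalue distributions of $C'(y)$ and $C(y)$ are within $\eps$ in total variation.
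\end{proposition}

\begin{proof}
By Lidskii's inequality, the sorted diagonal entries and the sorted eigenvalues of $Y$ differ by at most $c_1m'$ in total. All but $o(m')$ eigenvalues are within $\|C\|+1$ of some $a_\tau$. Give the matching indices type $\tau$ and delete the others. Then $|C'|_1\le c_2m'$ with $c_2$ independent of $a$ and $\eps$. We keep the name $m'$ for the new order.

The polynomial $\det C(y)$ is a product of integer polynomials, one for each piece. Pieces of bounded dimension give factors with bounded degrees and coefficients. By Lemma~\ref{lem:cluster}, there is a finite list of irreducible polynomials $P$, depending on $\eps$, whose multiplicities $e_P$ in $\det C(y)$ satisfy $\sum e_P\deg P\ge(1-\eps/2)m$ for large $k$. Let $e'_P$ be the multiplicity of $P$ in $\det C'(y)$. It suffices to show, for any fixed $\eta>0$ and rapidly growing $a$, that
\begin{equation}\label{eq:eP}
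e_P'/m'\ge e_P/m-\eta-o(1).
\end{equation}

Each $P(y-x\bm1)$ is monic in $x$ up to sign and has nonzero discriminant. So $P(a-x\bm1)$ has simple roots for rapidly growing $a$. Let $\theta$ be one of them. It is an eigenvalue of $C(a)$ of multiplicity at least $e_P$.

We first transfer this multiplicity, using L\"uck's argument \cite{Lu}. Let $f$ be the minimal polynomial of $\theta$. The product of the nonzero eigenvalues of $f(Y)$ is a nonzero integer, and $|Y|_1=O_a(m')$. Hence only $O_a(m'/\log(1/\delta))$ eigenvalues of $Y$ lie within $\delta$ of $\theta$ without being equal to it. Asymptotic cospectrality now gives $\mult(\theta,Y)\ge(e_P/m-o(1))m'$.

Write $\det C'(y)=P^{e'_P}Q$. At the point $a-\theta\bm1$, the determinant vanishes to order at least $\mult(\theta,Y)$, while $P$ vanishes to order one. Consider the resultant
\[
G(y)=\prod_{P(y-x\bm1)=0}Q(y-x\bm1),
\]
where the product is over the roots $x$. It is a nonzero integer polynomial of degree $O(m')$. The roots are analytic in $y$ near $a$, so $G$ vanishes at $a$ to order at least $\mult(\theta,Y)-e'_P$.

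By Hadamard's inequality, $|\det C'(y)|\le e^{|C'|_1}$ when all $|y_\tau|=1$. Gelfond's inequality for factors of polynomials shows that the coefficients of $Q$ are at most $e^{O(m')}$ in absolute value. The same bound follows for $G$. The constants here do not depend on $a$.

Let $(y_1-a_1)^{n_1}$ be the exact power dividing $G$. Then $a_1^{n_1}$ divides a nonzero coefficient, so $n_1=O(m'/\log a_1)$. The polynomial $\frac1{n_1!}\partial_1^{n_1}G(a_1,y_2,\dots,y_r)$ is nonzero, with integer coefficients of size $e^{O_{a_1}(m')}$. Repeat the argument with $y_2$, and so on. For rapidly growing $a$ we obtain a derivative of $G$, of total order at most $\eta m'$, that does not vanish at $a$. This proves \eqref{eq:eP}.
\end{proof}

\section{Signed graphs with almost all eigenvalues conjugate}\label{sec:constr}

Put $b=w+10$, which does not depend on $\Lambda$. Given $a$ and $k$, put $K=k+a_r+D/4$.

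\begin{proposition}\label{prop:constr}
Let $\Lambda$ be sufficiently large. There is $c_0$ such that, for rapidly growing $a$ and all large $k$, there is an algebraic integer $\lambda=\lambda(a,k)$ with $|\lambda-(K-1)|\le2$ and the following property. For infinitely many $j$ there is a $3$-colored signed graph, with adjacency matrix $A$ of order $n\in[km,c_0km]$, such that:
\begin{enumerate}[label=(\alph*)]
\item all but $k^{-10}n$ eigenvalues of $A$ are conjugates of $\lambda$;
\item $\lambda I-A+\frac12\bm u\bm u^\T\succeq0$, with $\bm u$ as in Lemma~\ref{lem:code};
\item all eigenvalues lie in $[-b,b]\cup[k,\infty)$, and at most $c_0m$ are below $-2.24$;
\item as $k\to\infty$ there are $(1+o(1))m$ eigenvalues in $[k,\infty)$, and when decreased by $k-1$ they are asymptotically equidistributed with those of $C(a)$.
\end{enumerate}
\end{proposition}

We use a theorem of Dvornicich and Zannier \cite[Corollary 1]{DZ}. Let $\Q^c$ be the field generated by all roots of unity, and let $f\in\Q^c[z,x]$ have positive degree in $x$. If $f(z^l,x)$ is irreducible over $\Q^c$ for all $l\ge1$, then $f(\zeta,x)$ is irreducible over $\Q^c$ for all but finitely many roots of unity $\zeta$.

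\begin{proof}
Implied constants may depend on $\Lambda$, but not on $a$, $k$ or $j$ unless indicated. Let $\ell_0$ be a large absolute constant.

\step{Step 1: cliques.}
Replace each vertex $x$ of the pattern graph, of type $\tau$, by a set $Q_x$ of $k+a_\tau$ vertices, which we call a \emph{clique}. Each edge $xx'$ gives one vertex shared by $Q_x$ and $Q_{x'}$, and there are no other intersections. Let $B$ be the incidence matrix of vertices and cliques, with one change of sign. If $xx'$ is negative and $x,x'$ have colors $c,c+1$ modulo $3$, then their shared vertex $v$ has $B_{vx}=-1$ and gets color $c+1$. Every other vertex of $Q_x$ gets the color of $x$. The off-diagonal part of $BB^\T$ defines a $3$-colored signed graph, and
\[
B^\T B=kI+C(a).
\]

Identify one unshared vertex of $Q_x$ with $x$, and call it the \emph{tip}. Place the other unshared vertices $\ell_0$ steps apart along a new positive path, whose remaining vertices are new. This path begins at a new vertex, the \emph{start}.

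The shared vertices form edge classes, and the other new vertices form $O(k)$ copies of classes. So the splitting extends to this graph with width $w$. From now on we write the adjacency matrix as $A=BB^\T+S$.

\step{Step 2: outputs.}
Call the tips, starts and shared vertices \emph{terminals}. Attach pendant positive paths of a common bounded length to all terminals, and let layer $l$ consist of the vertices $l$ steps along these paths. For the part of each small piece in each terminal class, choose a basis of $\{0,\pm1\}$ vectors with supports of size at most $w$. Let $\mathcal W$ consist of these vectors and of the columns of all frames into terminal classes. The vectors in $\mathcal W$ span the functions on the terminals.

For each $\bm w\in\mathcal W$, choose $l\ge1$ and add two vertices, its \emph{probes}. Join one to layer $4l$ and the other to layer $4l+1$, with signs given by $\bm w$. Use the same $l$ for all columns of a frame, and different values of $l$ for vectors whose supports meet. Boundedly many layers suffice, since by Bessel's inequality a vertex meets the chosen vectors of at most $w$ small pieces.

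The probes of a small piece are added to that piece. The probes of a frame $\Theta$ form two copies of $X$, on which the vector $\bm f$ is added to the piece of $(\bm f,i(\Theta))$. The enlarged pieces are orthogonal and $A$-invariant.

The group $M/t^kM$ is a vector space of dimension $O(k)$ over $\F_2$. Its Fourier transform is a product of $O(k)$ steps, each of which applies $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ in one coordinate. To each copy of $X$ formed by probes, attach a \emph{chain} of further copies of $X$. The biadjacency matrices between consecutive copies are these steps, with $\ell_0$ identity matrices before and after each. Every step is a multiple of an orthogonal matrix, so the pieces extend along the chain by transport. The vertices of the last copy correspond to the Fourier basis.

The \emph{outputs} are the vertices of these last copies and the probes of small pieces. There are $O(m)$ outputs, and the coordinate vector of each lies in a single piece.

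\emph{No eigenvector vanishes on all outputs.} Suppose that one does. The eigenvalue equations, read backwards along the chains, show that it vanishes on the chains and on all probes. The equations at the probes of $\bm w$ make it orthogonal to $\bm w$ on two consecutive layers, and hence on all layers, including layer $0$. So it vanishes on the terminals and their pendant paths. The equations at the tips now show that $B^\T$ annihilates it. Finally it vanishes along each path of Step 1, beginning at the start.

We next restore a $3$-coloring. The two probes of $\bm w$ and their neighbors in the layers induce a graph that switches to a positive one. A Fourier step consists of $4$-cycles that switch to have three negative edges, and these can be colored $1,1,2,3$. These subgraphs and the graph of Step 1 are joined by paths of length at least three, and some paths are pendant. By switching its inner vertices, such a path can be colored for any colors at its ends. We replace the graph and its pieces by their switched versions.

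\step{Step 3: units.}
By Lemma~\ref{lem:cluster}, after we set aside pieces of total dimension $O(kq^{-k}m)$, each piece has a basis of $O_k(1)$ integer vectors of norm $O_k(1)$. Call two pieces isomorphic if an isometry between them respects $A$, the outputs, and the projections of the three color indicators. For fixed $k$ there are finitely many isomorphism types. Restrict $j$ to a subsequence along which their frequencies converge.

Approximating these frequencies by rationals, we arrange the pieces in isomorphic groups, leaving out dimension at most $k^{-11}n$. The isomorphism type of a group does not depend on $j$, and its dimension can be taken as large as we like in terms of $k$.

To each group add a new clique of size $K$, as a new column of $B$, with a tip $o_0$ and a path as in Step 1. Count the start of this path as an output. If the group now has $s$ outputs, add a negative path $o_0o_1\cdots o_s$, and join $o_l$ to the $l$-th output by a path of two negative edges. The group together with its new vertices spans a rational invariant subspace, which we call a \emph{unit}. No eigenvector in a unit vanishes on all of $o_0,\dots,o_s$, because it would vanish on the outputs and the argument of Step 2 would apply.

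Add a variable $y_l$ to the diagonal entry at $o_l$, and let $P(x,y)\in\Q[x,y_0,\dots,y_s]$ be the resulting characteristic polynomial of a unit. We claim that $P$ is irreducible. Suppose that it has two nonconstant factors, which we take to be monic in $x$. Each $y_l$ occurs in only one of them. The derivative $\partial_l\partial_{l+1}\log P$ is minus the square of the $(o_l,o_{l+1})$ entry of the resolvent. This is not zero, because $o_lo_{l+1}$ is an edge. So all $y_l$ occur in the same factor, and some real number is an eigenvalue for every $y$. Set every $y_l=\sqrt{-1}$ and take the imaginary part of the Rayleigh quotient. The eigenvector then vanishes on all $o_l$, a contradiction.

Write $P=P_0-y_0P_1$. By irreducibility, the resultant of $P_0$ and $P_1$ in $x$ is a nonzero polynomial in $y_1,\dots,y_s$.

\step{Step 4: cycles of units.}
Let $n_0,\dots,n_s$ be distinct large primes. Arrange the units in arrays indexed by $\prod_l\Z/n_l$. The $O_k(1)$ groups left over receive no new vertices. If two units are neighbors in direction $l\ge1$, join their vertices $o_l$ by a negative edge. If they are neighbors in direction $0$, join their vertices $o_0$ by a path of three negative edges. This completes the graph.

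To color it, fix proper colorings $\chi_l\colon\Z/n_l\to\Z/3$ of the cycles. In the unit $(x_0,\dots,x_s)$, give $o_i$ the color $i+\sum_{l\ge1}\chi_l(x_l)$. This extends to the other new vertices in a way that does not depend on $x_0$.

An array decomposes into invariant \emph{components}, indexed by tuples $(z_0,\dots,z_s)$ with $z_l^{n_l}=1$. The characteristic polynomial of a component is
\begin{equation}\label{eq:comp}
(x^2-1)P_0-(2x-z_0-z_0^{-1})P_1,\qquad\text{where } y_l=-z_l-z_l^{-1}\text{ for }l\ge1 .
\end{equation}
Take $n_1,\dots,n_s$ large and $z_1,\dots,z_s\ne1$. The fields $\Q(y_l)$ are linearly disjoint and of large degree, so $P_0$ and $P_1$ remain coprime. Their roots interlace and are therefore simple. Put
\[
\varphi(x)=2x-(x^2-1)P_0/P_1 .
\]
Apart from at most two roots $\pm1$, the roots of \eqref{eq:comp} are the solutions of $\varphi(x)=z_0+z_0^{-1}$.

The real rational function $\varphi$ has a simple real pole. It also has a real zero, since \eqref{eq:comp} is the characteristic polynomial of a Hermitian matrix when $z_0=\sqrt{-1}$. So $\varphi^2-4$ changes sign and is not a square in $\mathbb C(x)$. Thus a root $\omega$ of $\omega+\omega^{-1}=\varphi$ generates a quadratic extension of $\mathbb C(x)$, and it has valuation $\pm1$ above the simple pole. By Eisenstein's criterion, $z^l-\omega$ is irreducible over this extension. Hence $z^{2l}-\varphi z^l+1$ is irreducible over $\mathbb C(x)$ for every $l$.

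Clear the denominator of $\varphi$ and apply the theorem of Dvornicich and Zannier. For large $n_0$ and $z_0\ne1$, the solutions of $\varphi(x)=z_0+z_0^{-1}$ are simple and mutually conjugate. All tuples with every $z_l\ne1$ are conjugate over $\Q$. So the eigenvalues of all these components, apart from at most two in each, are conjugates of one algebraic integer. If the units and primes are large enough, this accounts for all but $k^{-10}n$ eigenvalues.

\step{Step 5: locating the spectrum.}
Every row of $S$ has $\ell^1$ norm at most $b$, and now $B^\T B=(kI+C(a))\oplus KI$. Weyl's inequality gives the first part of (c). No edge of $S$ joins two vertices that lie in cliques, so $|B^\T(S+I)B|_1=O(m)$. As there are $o(m)$ units, Lemma~\ref{lem:pert} gives (d).

For the rest of (c), note that $A\succeq S$. After $O(m)$ vertices are deleted, $S$ is orthogonally equivalent to a direct sum of paths of two kinds. One kind has diagonal entries $-1$ at least $\ell_0$ apart, and the other has edges of weight $\sqrt2$ at least $\ell_0$ apart. As $\ell_0\to\infty$, their norms are at most $\sqrt5+o(1)$ and $3/\sqrt2+o(1)$. To see this, take absolute values and apply the Perron--Frobenius bound to a sum of geometric sequences centered at the special entries, with ratio $(\sqrt5-1)/2$ or $1/\sqrt2$. Since $\sqrt5<2.24$, part (c) follows.

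For rapidly growing $a$, the largest $|T|$ eigenvalues of $C(a)$ are within $1$ of those of $a_rI+W$, and the others are at most $a_r/2$. Take $\Lambda$ so large that $b/D$ is small. By \eqref{eq:W}, the spectrum of $A$ consists of
\begin{itemize}
\item one eigenvalue within $b+1$ of $K+3D/4$,
\item as many eigenvalues in the \emph{window} $[K-b,K+b]$ as there are units, and
\item eigenvalues at most $K-D/8$.
\end{itemize}
The normalized indicator $\bm q$ of a clique from Step 3 satisfies $\|A\bm q-(K-1)\bm q\|<2$. So each component has an eigenvalue within $2$ of $K-1$, and by counting this is its only eigenvalue in the window. It is the largest eigenvalue of the component, because the component is repeated in every array while $\lambda_1(A)$ is simple. Let $\lambda$ be the largest eigenvalue in the window. It does not depend on $j$.

The top eigenvalue of a component is nondecreasing in $y_1,\dots,y_s$. To see its dependence on $z_0$, fix $y_1,\dots,y_s$ and let $\theta(y_0)$ be the largest root of $P$, for $0\le y_0\le1$. The corresponding unit eigenvector $\bm v$ is close to $\bm q$. The equation at $o_0$ then gives $\theta'(y_0)=\bm v(o_0)^2=\Omega(1/k)$. The top eigenvalue of the component solves
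\[
x=\theta\Big(\frac{2x-z_0-z_0^{-1}}{x^2-1}\Big).
\]
It therefore rises by $\Omega(k^{-3})$ when $z_0$ moves from $1$ to a root of unity near $-1$. So $\lambda$ is attained with every $z_l\neq1$, which proves (a). Moreover, the components with $z_0=1$ have all eigenvalues at most $\lambda-k^{-4}$.

\step{Step 6: positivity.}
The projection of $\bm u$ onto an array is invariant under the shift in direction $0$. So $\bm u$ is orthogonal to all components with $z_0\neq1$, and in particular to $\ker(\lambda I-A)$. The matrix $\lambda I-A$ has exactly one negative eigenvalue. By interlacing and the determinant formula for a rank-one update, (b) follows from
\begin{equation}\label{eq:psd}
\sum_{\theta\ne\lambda}\frac{u_\theta}{\lambda-\theta}<-2,
\end{equation}
where $u_\theta$ is the squared norm of the projection of $\bm u$ onto the $\theta$-eigenspace.

We first show that the window has total weight at most $k^{-5}n$. Let $A^\circ$ be $BB^\T+S$ without the columns added in Step 3. Its spectrum lies in $[-b,2k]$, at distance more than $1$ from the window. Choose a polynomial $\pi$, independent of the units, that is at least $1$ on the window and at most $k^{-3}$ in absolute value on that part of $[-b,2k]$. The vector $\pi(A)\bm u-\pi(A^\circ)\bm u$ has entries $O_k(1)$, and it has $O_k(1)$ nonzero entries for each unit. So $\|\pi(A)\bm u\|^2\le k^{-5}n$ if the units are large enough. The window therefore contributes at most $n/k$ to \eqref{eq:psd}.

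The eigenvalues below $k+3a_r/4$ contribute $O(n/a_r)$. For the others we use the Davis--Kahan theorem. The following errors $o(1)$ tend to zero when first $k$ and then $a_r$ tends to infinity. Since $B^\T B/k\to I$, the spectral projection of $A$ for $[k+3a_r/4,\infty)$ is within $o(1)$ of the projection onto the span of the columns of $B$ that come from $T$ or from Step 3. All but $O(1)$ vertices of each clique from $T$ have color $1$. Also $n=O(k|T|)$. So the image of $\bm u$ under this projection has squared norm $(1+o(1))k|T|$ and makes an angle $o(1)$ with $B\bm1_T$.

By \eqref{eq:W}, the top eigenvector of $A$ makes an angle at most $10b/D+o(1)$ with $B\bm1_T$. So it has weight at least $0.99k|T|$, and the other eigenvalues in this range have total weight at most $0.02k|T|$. Altogether the sum in \eqref{eq:psd} is at most
\[
-\frac{0.99\,k|T|}{D}+\frac{0.02\,k|T|}{D/10}+O\Big(\frac n{a_r}\Big)+\frac nk\le-\frac{k|T|}{2D}<-2 .\qedhere
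\]
\end{proof}

\section{Structure of near-extremal signed graphs}\label{sec:struct}

We need a local form of Hoffman's structure theory \cite{Ho}. Signed versions of that theory appear in \cite{GMST,CKLY}. We give a short proof of the form we use.

\begin{lemma}\label{lem:hoffman}
For every integer $b\geq 2$ there is $\Delta_1$ with the following property. Let $A$ be a signed adjacency matrix whose principal submatrices of order at most $\Delta_1$ have no eigenvalue below $-b$. Then $A=BB^\T+S$, where $B$ is a $\{0,\pm1\}$ matrix, every row of $B$ and of $S$ has $\ell^1$ norm at most $\Delta_1$, and the supports of any two columns of $B$ share at most $\Delta_1$ vertices.
\end{lemma}

\begin{proof}
Let $s$ be large, and let $o(1)$ refer to $s\to\infty$. Each step below involves $O_{b,s}(1)$ vertices. We regard these as vectors with Gram matrix $A+bI$.

Call a set $Q=\{u_1,\dots,u_s\}$ of vertices, each taken with a sign, an \emph{$s$-clique} if all its pairwise inner products are $1$. Its mean $f_Q$ has norm $1+o(1)$. The vectors $u_i-f_Q$ have Gram matrix $(b-1)(I-J/s)$, so
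\begin{equation}\label{eq:var}
\sum_i\langle v,u_i-f_Q\rangle^2\le b\|v\|^2\qquad\text{for every vector }v .
\end{equation}
For a vertex $v$ this gives $\langle v,f_Q\rangle=\psi_Q(v)+o(1)$ with $\psi_Q(v)\in\{0,\pm1\}$. Applying \eqref{eq:var} to $f_{Q'}$ shows that $\langle f_Q,f_{Q'}\rangle$ is within $o(1)$ of $0$ or $\pm1$. It is near $\pm1$ exactly when $\psi_Q=\pm\psi_{Q'}$, and then $f_Q=\pm f_{Q'}+o(1)$. Let the columns of $B$ be the functions $\psi_Q$, one from each pair $\pm\psi_Q$. By Bessel's inequality, a vertex lies in at most $2b$ columns.

Suppose that a vector $v$ of norm $O_b(1)$ has inner product at least $1/2$ with sufficiently many signed vertices. By Ramsey's theorem, some $s$ of them have equal pairwise inner products. The common value is $1$, since otherwise their mean would have norm $o(1)$. So $\langle v,f_Q\rangle\ge1/2$ for an $s$-clique $Q$ among them.

For a vertex $v$, put $v'=v-\sum\psi_Q(v)f_Q$, summed over the columns. Then $\langle v',f_Q\rangle=o(1)$ for every $s$-clique $Q$, while $\langle v',u\rangle=S_{uv}+o(1)$ for $u\ne v$. By the previous paragraph, the row of $S$ at $v$ has boundedly many nonzero entries. Similarly, if two columns shared many vertices, these would contain an $s$-clique $Q$ with $\psi_Q$ equal to both columns up to sign.
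\end{proof}

\begin{proposition}\label{prop:struct}
There are $\Delta$, depending only on $b$, and $c_1$, independent of $a$, with the following property. Fix a rapidly growing $a$, and let $k\to\infty$ along a sequence. For each $k$ take a graph from Proposition~\ref{prop:constr}, with its values of $\lambda$, $m$ and $n$. Let $A'$ be the adjacency matrix of a $p$-colorable signed graph of order $n'$, with maximum degree at most $p\lambda^2$ and $\lambda_{p+1}(A')\le\lambda$. Suppose that all but $2k^{-10}n'$ of its eigenvalues are conjugates of $\lambda$.

Put $m'=mn'/n$. Then there are symmetric integer matrices $Y$ of order $(1+o(1))m'$, asymptotically cospectral with $C(a)$, such that $\sum_{x\ne x'}|Y_{xx'}|\le c_1m'$,
\begin{equation}\label{eq:few}
\lambda_{p+1}(Y)\le a_r+D/4+\Delta,
\end{equation}
and, for every nonempty set $U$ of indices,
\begin{equation}\label{eq:dense}
\lambda_1(Y[U])\ge\frac1{|U|}\Big(\sum_{x\in U}Y_{xx}+\frac12\sum_{x\ne x'\in U}|Y_{xx'}|\Big)-\Delta .
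\end{equation}
Sums over $x\ne x'$ run over ordered pairs.
\end{proposition}

\begin{proof}
Conjugate eigenvalues of an integer matrix have equal multiplicities. So the eigenvalue distributions of $A$ and $A'$ differ by $O(k^{-10})$ in total variation. Hence (c) and (d) of Proposition~\ref{prop:constr} hold for $A'$ and $m'$, up to $O(k^{-9}m')$ eigenvalues. Also $\mult(-2,A')=O(k^{-9}m')$.

\step{Step 1: finding the cliques.}
Take a maximal family of disjoint, mutually nonadjacent sets of at most $\Delta_1$ vertices, each inducing an eigenvalue below $-b$. It has $O(k^{-9}m')$ members. Delete these sets and their neighbors, which is $O(k^{-7}m')$ vertices, and apply Lemma~\ref{lem:hoffman}. The matrix $B^\T B$ then has $O(k^{-7}m')$ eigenvalues in $(b+\Delta_1,k-\Delta_1)$.

Consider a column with $s$ nonzero entries. The spectral measure of $B^\T B$ at the corresponding coordinate vector has mean $s$ and variance at most $\Delta_1^2s$. By Chebyshev's inequality, there is $\Delta_2=\Delta_2(b)$ such that only $O(k^{-7}m')$ columns have $\Delta_2\le s\le k/2$. Discard these columns, and move the contributions of the columns with $s<\Delta_2$ into $S$. We keep the names $B$ and $S$.

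Now $A'-(BB^\T+S)$ is positive semidefinite and is supported on $o(m')$ vertices. The rows of $S$ have $\ell^1$ norm $O_b(1)$. By Chebyshev's inequality again, all but a fraction $O(1/k)$ of the eigenvalues of $B^\T B$ are at least $k/4$. So $B$ has $(1+o(1))m'$ columns. Put $Y=B^\T B-kI$. Weyl's inequality gives \eqref{eq:few}.

\step{Step 2: the cliques rarely interact.}
Call a vertex \emph{covered} if it lies in a column. Call it \emph{plain} if it lies in exactly one column, has $S_{vv}=-1$, and has no covered neighbor in $S$. We claim that all but $O(m')$ covered vertices are plain, with a constant independent of $a$.

The matrices $S$ and $A'$ differ by rank $O(m')$. So $S$ has $O(m')$ eigenvalues that are below $-2.24$ or equal to $-2$. Since $S$ has bounded degree, it suffices to find, next to almost every covered vertex $v$ that is not plain, either a vector with Rayleigh quotient below $-2.24$ or an eigenvector of $S$ for $-2$. Ignoring $o(m')$ vertices $v$, we may assume that each diagonal entry of $S$ within distance two of $v$ is minus the number of columns through that vertex.

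If $S_{vv}\le-3$ we are done. If $S_{vv}=-2$, then either $\bm e_v$ is an eigenvector, or $v$ and a neighbor give an eigenvalue at most $-1-\sqrt2$. Otherwise $S_{vv}=-1$ and $v$ has a covered neighbor $v'$. The submatrix on $\{v,v'\}$ suffices unless $S_{v'v'}=-1$ and $S_{vv'}=\pm1$, and we may switch to make $S_{vv'}=1$.

Either $\bm e_v-\bm e_{v'}$ is an eigenvector for $-2$, or there is a third vertex $u$ for which the integers $s_\pm=S_{uv}\pm S_{uv'}$ have $s_-\ne0$. If $S+2.24I$ were positive semidefinite on $\{v,v',u\}$, a Schur complement would give
\[
\frac{s_+^2}{4.48}+\frac{s_-^2}{0.48}\le2.24 .
\]
But $s_+\equiv s_-\pmod 2$, so the left side exceeds $2.3$. This proves the claim.

Plain vertices contribute nothing to $B^\T(S+I)B$ or to the off-diagonal part of $Y$. So the entries of both have total absolute value $O(m')$. This gives $c_1$, and Lemma~\ref{lem:pert} shows that $Y$ is asymptotically cospectral with $C(a)$.

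\step{Step 3: using the coloring.}
By Lemma~\ref{lem:hoffman}, there is $\Delta_3=\Delta_3(b)$ such that each vertex $v$ of a column $x$ has $A'_{vv'}=B_{vx}B_{v'x}$ for all but $\Delta_3$ vertices $v'$ of that column. Divide the column into two parts by sign, and call a part \emph{large} if it has more than $2\Delta_3$ vertices. Any two vertices of a large part have a common positive neighbor, so a large part has only one color. If both parts are large, their colors differ.

Let $c_+$ and $c_-$ be the colors of the large parts. Let $\bm r_x\in\R^p$ be the unit vector in the direction of $\bm e_{c_+}-\bm e_{c_-}$, where a term is omitted if that part is not large. If $v$ lies in large parts of both $x$ and $x'$, then
\[
B_{vx}B_{vx'}\langle\bm r_x,\bm r_{x'}\rangle\ge\tfrac12 .
\]
For $x\neq x'$ we have $Y_{xx'}=\sum_vB_{vx}B_{vx'}$. As $x,x'$ range over $U$, only $O_b(|U|)$ of these terms involve a part that is not large. Therefore \eqref{eq:dense} follows from
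\[
|U|\,\lambda_1(Y[U])\ge\sum_{x,x'\in U}Y_{xx'}\langle\bm r_x,\bm r_{x'}\rangle .\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The constants $b$ and $\Delta$ do not depend on $\Lambda$. Fix $\Lambda$ large enough for Proposition~\ref{prop:constr} and so that $D>8\Delta$. This fixes the types of the pattern graph and the constants $c_0,c_1,c_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $(a,k)$ \emph{convergent} if $N_{\alpha,\beta}(d)/d$ converges for some $\alpha,\beta$ satisfying \eqref{eq:par} with $\lambda=\lambda(a,k)$. We have $|\lambda(a,k)-(k+a_r+D/4-1)|\le2$, and $D/4$ is an integer. So it suffices to find one rapidly growing $a$ for which only finitely many pairs $(a,k)$ are convergent. Suppose that there is none.

Consider a convergent pair, and put $\gamma=(1-k^{-10})/\deg\lambda$. The graphs of Proposition~\ref{prop:constr} have $\mult(\lambda,A)\ge\gamma n$. By Lemma~\ref{lem:code}(a), the limit of $N_{\alpha,\beta}(d)/d$ is at least $1/(1-\gamma)$. Since the limit exists, for \emph{every} large $n'$ there is a code of size $n'$ in dimension $(1-\gamma+o(1))n'$. Lemma~\ref{lem:code}(b) turns it into a signed graph on $n'-O_{\alpha,\beta}(1)$ vertices that satisfies the hypotheses of Proposition~\ref{prop:struct}. Fix one graph from Proposition~\ref{prop:constr}, with its $X$ and $n$. Choose $n'\ge n$ so large that all this holds, and so that $|X|n'/n$ is within a factor $1\pm1/k$ of $2^l/3$ for some integer $l$.

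For each $\eps>0$, choose $a$ as in Proposition~\ref{prop:height}, and let $k\to\infty$ through convergent pairs. Proposition~\ref{prop:struct} gives matrices $Y$, and Proposition~\ref{prop:height} turns them into matrices $C'$. Now let $\eps\to0$, choosing a sufficiently large $k$ for each $\eps$. The resulting sequence satisfies the hypotheses of Proposition~\ref{prop:pattern}. We obtain principal submatrices $W'$ of $Y-a_rI$, of bounded norm, that model an approximate action of $\wt\Gamma$ on sets $X'$ with $|X'|\sim2^l/3$.

By Proposition~\ref{prop:size}, along a subsequence there are $p+1$ disjoint subsets of $X'$, each of size $\Omega(|X'|)$, that are almost invariant under $\Gamma_1$. Take their products with $\cO\times\{1,\dots,\Lambda\}$. All the elements $vs_{ii'}$ lie in $\Gamma_1$. So after removing $o(|X'|)$ indices, we get $p+1$ disjoint sets with no nonzero entries of $W'$ between them. Within each set, almost every row has zero diagonal entry and $D$ nonzero entries.

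By \eqref{eq:dense}, the principal submatrix of $Y$ on each of these sets has an eigenvalue at least $a_r+D/2-\Delta-o(1)$. Interlacing and \eqref{eq:few} now give
\[
a_r+\frac D2-\Delta-o(1)\le\lambda_{p+1}(Y)\le a_r+\frac D4+\Delta ,
\]
which contradicts $D>8\Delta$.
\end{proof}

\end{document}
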